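\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{IntroTheorem}{Theorem}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Algorithm}[Theorem]{Algorithm}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\n}{\mathfrak{n}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Rationality of the D'Angelo type of real hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that the D'Angelo type of an arbitrary smooth real hypersurface in $\C^n$, when it is finite, is a rational number and is attained by a holomorphic curve.
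Pseudoconvexity is not assumed.
For this, we give an exact formula for the type in terms of \L{}ojasiewicz exponents of holomorphic ideals.
If $N$ is the integer part of the type, the curve can be chosen with multiplicity at most $N^{n-2}$, and this bound is asymptotically sharp.
We also obtain an algorithm that computes the type, and we determine all the numbers that occur as types in $\C^3$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In what follows, $M\subset\C^n$, $n\ge 2$, is a smooth real hypersurface, $p$ is a point of $M$, and $r$ is a defining function of $M$ near $p$.
A \emph{curve} at $p$ is a non-constant holomorphic germ $\gamma:(\C,0)\to(\C^n,p)$.
We write $\nu$ for the order of vanishing at $0\in\C$.
The \emph{multiplicity} $\nu(\gamma)$ is the least order of a component of $\gamma-p$.
The \emph{D'Angelo type} of $M$ at $p$, introduced in \cite{DA}, is
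\[
\Delta(M,p)=\sup_\gamma\frac{\nu(r\circ\gamma)}{\nu(\gamma)}.
\]
On the boundary of a pseudoconvex domain, its finiteness is equivalent to a subelliptic estimate for the $\bar\partial$-Neumann problem on $(0,1)$-forms (\cite{Catlin1}, \cite{Catlin2}).
The type need not be an integer, and the supremum involves singular curves of arbitrarily large multiplicity.
Our aim is to answer the following two questions at every point of finite type.
\begin{enumerate}[(a)]
\item Is $\Delta(M,p)$ a rational number?
\item Is the supremum attained, and how singular must an extremal curve be?
\end{enumerate}

The analogous invariant $\Delta(I)$ of a holomorphic ideal $I$ is its \L{}ojasiewicz exponent.
It is rational by Lejeune-Jalabert and Teissier \cite{LT}.
P\l{}oski \cite{Ploski} studied its possible values, and Heier and Lazarsfeld \cite{HL} described curves that compute it.
To pass from hypersurfaces to ideals, D'Angelo writes a Taylor polynomial of $r$ of large degree as $2\re h+\|f\|^2-\|g\|^2$, with $h,f,g$ holomorphic, and sets $I(U)=\langle h,f-Ug\rangle$ for a unitary matrix $U$.
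He proves (\cite{DA}, \cite{DAbook}) that
\begin{equation}\label{factor two}
\sup_U\Delta(I(U))\le\Delta(M,p)\le 2\sup_U\Delta(I(U)).
\end{equation}
The second inequality is an equality under a positivity condition, called property P, which pseudoconvex hypersurfaces satisfy (\cite{DA} Theorem 5.3).
In that case (a) and (b) reduce to the results on ideals.
In general, \eqref{factor two} determines the type only up to a factor of two.

The type is known to be computed by smooth curves for convex domains \cite{McNeal}, under a Newton non-degeneracy condition \cite{Kamimoto}, and when it is less than four \cite{MM}.
At a point of infinite type, the supremum need not be attained by a holomorphic curve \cite{FN}.
To our knowledge, neither (a) nor (b) has been answered for general hypersurfaces.
See \cite{Nicoara} for a recent survey of the type.

In Section 3, we replace \eqref{factor two} by an equality that needs no positivity.
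The ideals that appear in it are generated by products.
\begin{IntroTheorem}[Theorem \ref{formula}]\label{intro formula}
Let $\rho$ be a polynomial in $z$ and $\bar z$ that vanishes at the origin. Then
\[
\Delta(\rho)=\max\Delta(\langle f_1g_1,\dots,f_sg_s\rangle),
\]
where the maximum is taken over all expressions $\rho=\sum_{j=1}^s f_j\overline{g_j}$ with holomorphic polynomials $f_j,g_j$.
\end{IntroTheorem}
Here $\Delta(\rho)$ is defined by the same supremum as $\Delta(M,p)$.
The proof uses a basis of the polynomials whose members have distinct orders along a given curve.
The facts about holomorphic ideals that we need are recalled, with proofs, in Section 2.

In Section 4, we answer (a) and (b).
\begin{IntroTheorem}[Theorem \ref{rationality}]\label{intro rationality}
Assume that $\Delta(M,p)$ is finite, and let $N$ be its integer part.
Then $\Delta(M,p)$ is attained by a polynomial curve of multiplicity at most $N^{n-2}$.
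In particular, it is a rational number with denominator at most $N^{n-2}$.
\end{IntroTheorem}
We prove rationality also for real submanifolds of any codimension, and for the $q$-types of D'Angelo and Catlin.
The bound on the multiplicity leads to an algorithm for computing the type (Algorithm \ref{algorithm}).

In Section 5, we ask which rational numbers occur.
We give the complete list in $\C^3$.
For $n\ge4$ we do not determine the list, but we show that the bound $N^{n-2}$ is sharp up to a factor that tends to $1$ as $N\to\infty$.
\begin{IntroTheorem}[Theorems \ref{three space} and \ref{sharp}]\label{intro values}
We have the following.
\begin{enumerate}
\item The finite D'Angelo types of smooth real hypersurfaces in $\C^3$ are exactly the integers $N\ge2$ and the numbers
\[
N+\frac ba,\qquad N,a,b\in\Z,\quad 0<b<a\le N-2.
\]
\item For $n\ge3$ and every integer $N\ge 2n+2$, some real algebraic hypersurface in $\C^n$ has a point of type $N+(N-n-1)^{-(n-2)}$.
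\end{enumerate}
\end{IntroTheorem}
Thus the types in $\C^3$ are $2$, $3$, $4$, $\frac92$, $5$, $\frac{16}3$, $\frac{11}2$, $\frac{17}3$, $6$, and so on.

\section{Orders of contact}
\subsection{Type of a set of power series}
In this subsection, we fix the notation and make two standard reductions, both of which go back to \cite{DA}.

Let $z=(z_1,\dots,z_m)$, $m\ge1$, and let $\n$ be the maximal ideal of $\C[[z,\bar z]]$.
Curves in $\C^m$ are based at the origin, and their parameter is $\tau$.
For $\rho\in\C[[z,\bar z]]$ and a curve $\gamma$, the composition $\rho\circ\gamma$ lies in $\C[[\tau,\bar\tau]]$.
Its order $\nu(\rho\circ\gamma)$ is the least total degree of one of its terms, and $\nu(0)=\infty$.
The degree of a polynomial in $z,\bar z$ is its total degree.
\begin{Definition}
For a curve $\gamma$, a series $\rho$, and a subset $R\subset\n$, we put
\[
v_\gamma(\rho)=\frac{\nu(\rho\circ\gamma)}{\nu(\gamma)},\qquad
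v_\gamma(R)=\inf_{\rho\in R}v_\gamma(\rho),\qquad
\Delta(R)=\sup_\gamma v_\gamma(R).
\]
We call $\Delta(R)$ the \emph{type} of $R$.
We say that $\gamma$ \emph{computes} $\Delta(R)$ if $v_\gamma(R)=\Delta(R)$.
\end{Definition}
The function $v_\gamma$ satisfies
\begin{equation}\label{valuation}
\begin{gathered}
v_\gamma(\rho\sigma)=v_\gamma(\rho)+v_\gamma(\sigma),\qquad
v_\gamma(\bar\rho)=v_\gamma(\rho),\\
v_\gamma(\rho+\sigma)\ge\min\{v_\gamma(\rho),v_\gamma(\sigma)\},
\end{gathered}
\end{equation}
and $v_\gamma(\n^k)=k$.
Hence $\Delta(R)\ge1$, and $\Delta(R)$ depends only on the ideal generated by $R$.
If $v_\gamma(R)$ is finite, it is a rational number whose denominator divides $\nu(\gamma)$.
These numbers are unchanged by holomorphic changes of the coordinates $z$ or of the parameter $\tau$.
We identify a smooth germ with its Taylor series, so that $\Delta(M,p)=\Delta(r)$.

\begin{Lemma}\label{truncation}
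Let $R\subset\n$, and let $D$ be an integer with $\Delta(R)<D+1$.
Let $R_D$ be the set of the Taylor polynomials $\rho_D$ of degree at most $D$ of the elements $\rho\in R$.
Then $v_\gamma(R_D)=v_\gamma(R)$ for every curve $\gamma$.
\end{Lemma}
\begin{proof}
We have $v_\gamma(\rho-\rho_D)\ge D+1$ for every $\rho$. Therefore
\[
\min\{v_\gamma(R_D),D+1\}=\min\{v_\gamma(R),D+1\}=v_\gamma(R)<D+1.\qedhere
\]
\end{proof}
We call a series \emph{mixed} if it has no term of the form $z^\alpha$ or $\bar z^\alpha$.
\begin{Lemma}\label{normal variable}
We write the points of $\C^n$ as $(z,w)\in\C^{n-1}\times\C$.
\begin{enumerate}
\item Assume that $\Delta(M,p)$ is finite, with integer part $N$.
Then there are holomorphic coordinates $(z,w)$ centered at $p$, and a real mixed polynomial $\rho(z,\bar z)$ of degree at most $N$, such that $\Delta(\rho)=\Delta(M,p)$ and $v_{(\gamma,0)}(r)=v_\gamma(\rho)$ for every curve $\gamma$ in $\C^{n-1}$.
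\item If $\rho(z,\bar z)$ is a real mixed polynomial, then the hypersurface $2\re w+\rho=0$ has type $\Delta(\rho)$ at the origin.
\end{enumerate}
\end{Lemma}
\begin{proof}
(1) Let $h$ be the sum of the holomorphic terms of degree at most $N$ in the Taylor series of $r$ at $p$.
Since $dh(p)=\partial r(p)\ne0$, we can take $w=h$ as the last coordinate.
Taking the holomorphic part of a series commutes with holomorphic substitutions that fix the origin.
So the holomorphic part of $r$ is now $w$ modulo terms of degree greater than $N$.

Let $\gamma=(\gamma',\gamma_n)$ be a curve in $\C^n$.
The holomorphic part of $r\circ\gamma$ is $\gamma_n$ modulo terms of degree at least $(N+1)\nu(\gamma)$.
As $\nu(r\circ\gamma)<(N+1)\nu(\gamma)$, it follows that $\nu(\gamma_n)\ge\nu(r\circ\gamma)$.
Put $r_0=r|_{w=0}$.
If $v_\gamma(r)>1$, then $\nu(\gamma')=\nu(\gamma)$, and $r-r_0\in\langle w,\bar w\rangle$ gives $v_{\gamma'}(r_0)\ge v_\gamma(r)$.
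Since $\Delta(r_0)\ge 1$, we obtain $\Delta(r_0)\ge\Delta(r)$, and the reverse inequality is clear.
The series $r_0$ is real and has no holomorphic term of degree at most $N$.
Thus $\rho=(r_0)_N$ is mixed, and it has the required properties by Lemma \ref{truncation}.

(2) The curves $(\gamma',0)$ show that the type is at least $\Delta(\rho)$.
For any curve $\gamma=(\gamma',\gamma_n)$, the series $\rho\circ\gamma'$ is mixed.
So the order of the defining function along $\gamma$ is $\min\{\nu(\gamma_n),\nu(\rho\circ\gamma')\}$.
This is at most $\nu(\gamma)$ if $\nu(\gamma)=\nu(\gamma_n)$, and at most $\Delta(\rho)\nu(\gamma)$ if $\nu(\gamma)=\nu(\gamma')$.
\end{proof}

\subsection{Curves computing the type of a holomorphic ideal}
The two propositions in this subsection are essentially known.
The first is the curve selection theorem of Heier and Lazarsfeld \cite{HL}, combined with B\'ezout's theorem.
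We prove it by P\l{}oski's method of characteristic polynomials \cite{Ploski}.
A branch of a one-dimensional analytic germ is regarded as a curve through its normalization.
\begin{Proposition}\label{ideal case}
Let $D\ge1$, and let $F\subset\C[z]$ be a finite set of polynomials of degree at most $D$ that vanish at the origin.
Then $\Delta(F)$ is computed by a curve of multiplicity at most $D^{m-1}$.
Moreover, either $\Delta(F)\le D^m$ or $\Delta(F)=\infty$.
\end{Proposition}
\begin{proof}
Suppose that $m-1$ polynomials of degree at most $D$ define a germ of dimension one at the origin.
Intersecting with a general hyperplane and using B\'ezout's theorem, we see that each branch of this germ has multiplicity at most $D^{m-1}$.
We will find a branch of this kind that computes $\Delta(F)$.
Let $V$ be the germ at the origin of the zero set of $F$, and put $k=\dim V$.

Assume first that $k\ge1$.
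Choose $k-1$ independent linear forms whose zero set $H$ satisfies $\dim(V\cap H)=1$.
A general linear combination of $F$ does not vanish identically on a given irreducible subgerm of $H$ of dimension at least two.
Hence $m-k$ general linear combinations of $F$ cut out in $H$ a germ of dimension one.
Any branch $\delta$ of $V\cap H$ is a branch of this germ, and $v_\delta(F)=\infty$.

Assume now that $k=0$.
By \cite{NR}, $m$ general linear combinations $P_1,\dots,P_m$ of $F$ generate an ideal of $\C\{z\}$ over which every element of $F$ is integral.
So $v_\gamma(P)=v_\gamma(F)$ for all $\gamma$, where $P=(P_1,\dots,P_m)$.
The map germ $P:(\C^m,0)\to(\C^m,0)$ is finite, and its degree $d$ is at most $D^m$.
For $1\le i\le m$, write
\[
\prod_{z\in P^{-1}(u)}(T-z_i)=T^d+\sum_{j=1}^d a_{ij}(u)T^{d-j},
\]
where the points near the origin are counted with multiplicity.
The germs $a_{ij}$ are holomorphic, vanish at $u=0$, and are not all zero.
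Put $\theta=\min_{i,j}\ord(a_{ij})/j$, so that $1/d\le\theta<\infty$.

Let $\gamma$ be any curve, and choose $i$ with $v_\gamma(z_i)=1$.
The identity $z_i^d=-\sum_j a_{ij}(P)z_i^{d-j}$ shows that $d\ge j\theta v_\gamma(P)+d-j$ for some $j$.
Hence $\Delta(F)\le1/\theta\le D^m$.

Next, choose $i,j$ with $\ord(a_{ij})=j\theta$, and a line $L$ through the origin on which $a_{ij}$ has this same order.
The germ $P^{-1}(L)$ has dimension one and is defined by $m-1$ linear combinations of $P_1,\dots,P_m$.
Let $\lambda$ be the largest value of $v_\delta(P)$ among its branches $\delta$.
Then $|z|=O(|P(z)|^{1/\lambda})$ on $P^{-1}(L)$, and so $a_{ij}(u)=O(|u|^{j/\lambda})$ on $L$.
This gives $j\theta\ge j/\lambda$, that is, $\lambda\ge1/\theta$.
Therefore a branch of $P^{-1}(L)$ computes $\Delta(F)$.
\end{proof}
In two variables, one can use instead the branches of the generators themselves.
This is due to Ch\k{a}dzy\'nski and Krasi\'nski \cite{CK}.
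\begin{Proposition}\label{plane case}
Let $F\subset\C[x,y]$ be a non-empty finite set of non-zero polynomials that vanish at the origin, and let $\gamma$ be a curve in $\C^2$.
Then there are $P\in F$ and a branch $\delta$ of $\{P=0\}$ with $v_\delta(F)\ge v_\gamma(F)$.
\end{Proposition}
\begin{proof}
Choose linear coordinates so that the line $x=0$ is tangent neither to $\gamma$ nor to any of the germs $\{P=0\}$, $P\in F$.
Each $P\in F$ is then a unit times a product of factors $y-\varphi(x)$, where the roots $\varphi$ are convergent Puiseux series of order at least one.
Likewise $\gamma$ is given by a Puiseux series $y=\psi(x)$ of order at least one, and $v_\gamma(P)=\sum_\varphi\ord(\psi-\varphi)$.
Among the roots of all the elements of $F$, take $\varphi_0$ with $\ord(\psi-\varphi_0)$ maximal.
Then $\ord(\varphi_0-\varphi)\ge\ord(\psi-\varphi)$ for every root $\varphi$.
So the branch $y=\varphi_0(x)$ has the required property.
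\end{proof}

\section{Product formula for the type}
In this section, we attach to each curve a set of holomorphic polynomials.
This set bounds the order of contact from below along all curves, and gives the exact order along the chosen one.
We fix an integer $D\ge1$, and we list the monomials $z^\alpha$, $|\alpha|\le D$, in an order in which the degree never decreases.

\subsection{Reduced bases along a curve}
\begin{Definition}
Let $\gamma$ be a curve.
A family of polynomials $e_\alpha\in\C[z]$, $|\alpha|\le D$, is a \emph{reduced basis} along $\gamma$ if:
\begin{enumerate}
\item $e_\alpha-z^\alpha$ is a linear combination of non-constant monomials that precede $z^\alpha$.
\item The finite values among the orders $\nu(e_\alpha\circ\gamma)$ are pairwise distinct.
\end{enumerate}
\end{Definition}
By (1), $e_0=1$, the other $e_\alpha$ vanish at the origin, and $\deg e_\alpha=|\alpha|$.
Also, for each $k\le D$, the $e_\alpha$ with $|\alpha|\le k$ form a basis of the polynomials of degree at most $k$.

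The next lemma is Gaussian elimination.
It is the linear form of the reduction by which one computes the semigroup of values of a branch (see e.g. \cite{Shibuta} Section 4.2).
\begin{Lemma}\label{reduced basis}
Along every curve $\gamma$ there is a reduced basis.
\end{Lemma}
\begin{proof}
We construct the $e_\alpha$ in the given order, starting from $e_0=1$.
For $\alpha\ne0$, begin with $e=z^\alpha$.
As long as $\nu(e\circ\gamma)$ is finite and equals $\nu(e_\beta\circ\gamma)$ for an earlier $\beta$, subtract from $e$ the multiple of $e_\beta$ that cancels the lowest term of $e\circ\gamma$.
The order of $e\circ\gamma$ is positive and increases at each step.
So $e_0$ is never used, and each other $e_\beta$ is used at most once.
When the process stops, put $e_\alpha=e$.
\end{proof}
We choose one reduced basis along each curve $\gamma$.
A monomial $z^\alpha\bar z^\beta$ is a linear combination of products $e_{\alpha'}\overline{e_{\beta'}}$ with $|\alpha'|\le|\alpha|$ and $|\beta'|\le|\beta|$.
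Hence every $\rho\in\C[z,\bar z]$ of degree at most $D$ has a unique expansion
\begin{equation}\label{expansion}
\rho=\sum_{|\alpha|+|\beta|\le D}c_{\alpha\beta}(\rho)\,e_\alpha\overline{e_\beta},\qquad c_{\alpha\beta}(\rho)\in\C.
\end{equation}
We have $c_{00}(\rho)=\rho(0)$.
If $\rho$ is mixed, then $c_{\alpha0}(\rho)=c_{0\beta}(\rho)=0$ for all $\alpha,\beta$.
\begin{Definition}
Let $R\subset\n$ be a set of polynomials of degree at most $D$. We put
\[
F_\gamma(R)=\{e_\alpha e_\beta\mid c_{\alpha\beta}(\rho)\ne0\text{ for some }\rho\in R\}\subset\C[z].
\]
\end{Definition}
This is a finite set of holomorphic polynomials that vanish at the origin.
Their degrees are at most $D$, however singular $\gamma$ may be.
\begin{Proposition}\label{key}
Let $R\subset\n$ be a set of polynomials of degree at most $D$, and let $\gamma$ be a curve. Then:
\begin{enumerate}
\item $v_\delta(F_\gamma(R))\le v_\delta(R)$ for every curve $\delta$.
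\item $v_\gamma(F_\gamma(R))=v_\gamma(R)$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(1) By \eqref{valuation}, $v_\delta(e_\alpha\overline{e_\beta})=v_\delta(e_\alpha e_\beta)$.
So the inequality follows from \eqref{expansion}.

(2) Put $n_\alpha=\nu(e_\alpha\circ\gamma)$.
If $n_\alpha$ or $n_\beta$ is infinite, then $(e_\alpha\overline{e_\beta})\circ\gamma=0$.
Otherwise $(e_\alpha\overline{e_\beta})\circ\gamma$ is a non-zero multiple of $\tau^{n_\alpha}\bar\tau^{n_\beta}$ plus terms of higher total degree.
Since the basis is reduced, different ordered pairs $(\alpha,\beta)$ give different monomials $\tau^{n_\alpha}\bar\tau^{n_\beta}$.
Thus the lowest terms cannot cancel when we substitute $\gamma$ in \eqref{expansion}, and
\[
\nu(\rho\circ\gamma)=\inf\{n_\alpha+n_\beta\mid c_{\alpha\beta}(\rho)\ne0\}.
\]
We conclude by dividing by $\nu(\gamma)$ and taking the infimum over $\rho\in R$.
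\end{proof}

\subsection{The formula}
\begin{Theorem}\label{formula}
Let $R\subset\n$ be a set of polynomials of degree at most $D$. Then:
\begin{enumerate}
\item $\Delta(R)=\max_\gamma\Delta(F_\gamma(R))$.
\item $\Delta(R)$ is computed by a curve of multiplicity at most $D^{m-1}$.
Either $\Delta(R)\le D^m$ or $\Delta(R)=\infty$.
\item If $R=\{\rho\}$, then $\Delta(\rho)$ is the maximum of $\Delta(\langle f_1g_1,\dots,f_sg_s\rangle)$ over all expressions $\rho=\sum_{j=1}^s f_j\overline{g_j}$ with $f_j,g_j\in\C[z]$.
Here the unit ideal is given type $0$.
\end{enumerate}
\end{Theorem}
\begin{proof}
Let $\gamma$ be a curve.
By Proposition \ref{ideal case}, $\Delta(F_\gamma(R))$ is computed by a curve $\delta$ with $\nu(\delta)\le D^{m-1}$.
Proposition \ref{key} gives
\begin{equation}\label{chain}
\begin{aligned}
v_\gamma(R)=v_\gamma(F_\gamma(R))&\le\Delta(F_\gamma(R))\\
&=v_\delta(F_\gamma(R))\le v_\delta(R)\le\Delta(R).
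\end{aligned}
\end{equation}

(1) By \eqref{chain}, $\Delta(R)=\sup_\gamma\Delta(F_\gamma(R))$.
By Proposition \ref{ideal case}, each $\Delta(F_\gamma(R))$ is either $\infty$ or a rational number in $[1,D^m]$ with denominator at most $D^{m-1}$.
There are finitely many such values, so the supremum is a maximum.

(2) Take $\gamma$ with $\Delta(F_\gamma(R))=\Delta(R)$.
Then $\Delta(R)$ is one of the values just described, and the curve $\delta$ in \eqref{chain} computes it.

(3) For any such expression and any curve $\delta$, \eqref{valuation} gives $v_\delta(\rho)\ge\min_j v_\delta(f_jg_j)$.
Hence $\Delta(\rho)\ge\Delta(\langle f_1g_1,\dots,f_sg_s\rangle)$.
By (1), equality holds for the expansion \eqref{expansion} along a suitable curve.
\end{proof}
\begin{Example}\label{nine halves}
Let
\[
\rho=2\re\bigl(\bar x(y^2-x^3)+\bar x^2xy+\bar yy^3\bigr),\qquad\gamma=(\tau^2,\tau^3).
\]
The monomials $1,x,y,x^2,xy,y^2,x^3,x^2y,xy^2,y^3$ have orders $0,2,3,4,5,6,6,7,8,9$ along $\gamma$.
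Among them, the reduction changes only $x^3$, which becomes $x^3-y^2$.
Thus
\[
F_\gamma(\rho)=\{x(x^3-y^2),\ x^3y,\ y^4\}.
\]
The value of $v_\delta$ on this set is $4$ when $\delta$ is a coordinate axis, and $9/2$ when $\delta=\gamma$.
So $\Delta(F_\gamma(\rho))=9/2$ by Proposition \ref{plane case}.
The expansion of $\rho$ in monomials gives instead $\langle xy^2,x^4,x^3y,y^4\rangle$, whose type is only $4$.
The proof of Theorem \ref{three space} will show that $\Delta(\rho)=9/2$.
\end{Example}

\section{Rationality of the D'Angelo type}
\subsection{Main theorem}
We now return from polynomials to smooth functions.
\begin{Theorem}\label{general sets}
Let $R\subset\n\subset\C[[z_1,\dots,z_m,\bar z_1,\dots,\bar z_m]]$ be any subset of finite type, and let $N$ be the integer part of $\Delta(R)$.
Then $\Delta(R)$ is computed by a curve of multiplicity at most $N^{m-1}$.
In particular, it is a rational number with denominator at most $N^{m-1}$.
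\end{Theorem}
\begin{proof}
By Lemma \ref{truncation}, we may replace $R$ by $R_N$.
Then Theorem \ref{formula} (2) applies with $D=N$.
\end{proof}
This applies, for example, to the ideal of a smooth real submanifold of any codimension, and to the ideal of a real analytic germ.
For hypersurfaces the exponent drops by one.
\begin{Theorem}\label{rationality}
Assume that $\Delta(M,p)$ is finite, and let $N$ be its integer part.
Then $\Delta(M,p)$ is attained by a polynomial curve of multiplicity at most $N^{n-2}$.
In particular, it is a rational number with denominator at most $N^{n-2}$.
\end{Theorem}
\begin{proof}
Take coordinates and a polynomial $\rho$ as in Lemma \ref{normal variable} (1).
By Theorem \ref{formula} (2), with $m=n-1$ and $D=N$, there is a curve $\delta$ that computes $\Delta(\rho)$ and satisfies $\nu(\delta)\le N^{n-2}$.
Then $\gamma=(\delta,0)$ computes $\Delta(M,p)$.
Now write $\gamma$ in the original coordinates, and discard its terms of degree greater than $\nu(r\circ\gamma)$.
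This changes neither $\nu(\gamma)$ nor $\nu(r\circ\gamma)$.
\end{proof}
\begin{Corollary}\label{finite values}
For fixed $n$ and $T$, only finitely many numbers at most $T$ are types of hypersurfaces in $\C^n$.
If $M$ is compact and all its points have finite type, then $p\mapsto\Delta(M,p)$ takes finitely many values.
\end{Corollary}
\begin{proof}
The first statement follows from the bound on the denominator.
The type is bounded near each point of finite type \cite{DA}, so the second follows from the first.
\end{proof}
Let $2\le q<n$.
For a complex affine subspace $S$ of dimension $n-q+1$ through $p$, consider the number $\Delta(r|_S)$.
Its infimum over all $S$ is, by definition, the \emph{D'Angelo $q$-type} of $M$ at $p$.
Its value for generic $S$ equals the \emph{Catlin $q$-type} of \cite{Catlin2}, by the main theorem of Brinzanescu and Nicoara \cite{BN}.
\begin{Corollary}\label{q types}
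The D'Angelo $q$-type and the Catlin $q$-type of $M$ at $p$ are rational whenever they are finite.
The infimum that defines the D'Angelo $q$-type is attained.
\end{Corollary}
\begin{proof}
By Theorem \ref{general sets}, the finite values of $S\mapsto\Delta(r|_S)$ are rational, and only finitely many of them lie below any given bound.
\end{proof}

\subsection{Algorithm for computing the type}
The bounds in Theorem \ref{formula} reduce the supremum to finitely many tests.
We make no claim of efficiency.
\begin{Algorithm}[Type of a polynomial]\label{algorithm}
\mbox{}\\
\textbf{Input:} $\rho\in\Q(\sqrt{-1})[z,\bar z]$ of degree $D\ge1$, with $\rho(0)=0$.\\
\textbf{Output:} $\Delta(\rho)\in\Q\cup\{\infty\}$.
\begin{enumerate}[1:]
\item $t\leftarrow1$.
\item \textbf{for all} integers $\mu,k$ with $1\le\mu\le D^{m-1}$ and $\mu\le k\le\mu D^m+1$ \textbf{do}
\item \quad Decide whether some $\gamma=\sum_{j=\mu}^k c_j\tau^j$, with $c_j\in\C^m$ and $c_\mu\ne0$, satisfies $\nu(\rho\circ\gamma)\ge k$.
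\item \quad If so, $t\leftarrow\max\{t,k/\mu\}$.
\item \textbf{end for}
\item \textbf{return} $t$ if $t\le D^m$, and $\infty$ otherwise.
\end{enumerate}
\end{Algorithm}
\begin{proof}
Line 3 asks for a real solution of finitely many polynomial equations and one inequality, with rational coefficients, in the real and imaginary parts of the $c_j$.
This is decidable by Tarski's theorem \cite{Tarski}.
A positive answer implies $\Delta(\rho)\ge k/\mu$, so $t\le\Delta(\rho)$ throughout.

Let $\delta$ be the curve given by Theorem \ref{formula} (2), and put $\mu=\nu(\delta)$.
If $\Delta(\rho)$ is finite, then it is at most $D^m$, and the truncation of $\delta$ passes the test with $k=\mu\Delta(\rho)$.
If $\Delta(\rho)=\infty$, the truncation passes the test with $k=\mu D^m+1$.
In both cases the output is correct.
\end{proof}

\section{Values of the D'Angelo type}
In this section, we construct hypersurfaces of prescribed type.
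To bound the type from above, we collect the terms of $\rho\circ\gamma$ according to the power of $\bar\tau$:
\[
\rho\circ\gamma=\sum_{j\ge0}A_j(\tau)\bar\tau^j.
\]
Then
\begin{equation}\label{coefficient}
\nu(\rho\circ\gamma)\le j+\nu(A_j)\qquad\text{for every }j.
\end{equation}
Once $\gamma$ is fixed, we write $f$ for $f\circ\gamma$ when $f$ is holomorphic.

\subsection{Hypersurfaces in three-space}
The \L{}ojasiewicz exponents of ideals of finite codimension in two variables are integers or numbers $N+b/a$ with $0<b<a<N$ (\cite{Ploski}, \cite{FGGP}).
The ideals in our formula are generated by products, and this excludes the denominator $a=N-1$.
We show that there is no further restriction on the types that are not integers.
\begin{Theorem}\label{three space}
The finite D'Angelo types of smooth real hypersurfaces in $\C^3$ are exactly the integers $N\ge2$ and the numbers $N+b/a$ with integers $N,a,b$ such that $0<b<a\le N-2$.
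Each of them occurs on a real algebraic hypersurface.
A type with integer part $N$ is always attained by a curve of multiplicity at most $\max\{1,N-2\}$.
\end{Theorem}
\begin{proof}
First we prove the restrictions.
Let $\Delta(M,p)$ be finite with integer part $N$, and let $\rho$ be the mixed polynomial of Lemma \ref{normal variable} (1).
Then $0\ne\rho\in\n^2$, and so $N\ge2$.
By Theorem \ref{formula}, some curve $\gamma$ computes $\Delta(\rho)$.
We form $F_\gamma(\rho)$ with $D=N$.
By Propositions \ref{plane case} and \ref{key}, there are $e_\alpha e_\beta\in F_\gamma(\rho)$, with $c_{\alpha\beta}(\rho)\neq0$, and a branch $\delta$ of its zero set such that
\[
v_\delta(\rho)\ge v_\delta(F_\gamma(\rho))\ge v_\gamma(F_\gamma(\rho))=\Delta(\rho).
\]
Thus $\delta$ computes $\Delta(\rho)$.
Since $\rho$ is mixed, both $\alpha$ and $\beta$ are non-zero.
Hence $\delta$ is a branch of $\{e=0\}$ for a polynomial $e\in\{e_\alpha,e_\beta\}$ of degree at most $N-1$.
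If $e$ is homogeneous, then $\delta$ is a line and $\nu(\delta)=1$.
Otherwise
\[
\nu(\delta)\le\ord e\le\deg e-1\le N-2.
\]
This proves the last assertion, and it shows that $\Delta(M,p)$ is one of the listed numbers.

Next we realize each listed number.
By Lemma \ref{normal variable} (2), it suffices to find a real mixed polynomial of that type in two variables $x,y$.

For $N=2$, take $|x|^2+|y|^2$.
For an integer $N\ge3$, take $2\re(\bar xx^{N-1})+|y|^2$.
Along a curve, the lowest terms of the two summands are different monomials in $\tau,\bar\tau$.
So the order is $\min\{N\nu(x),2\nu(y)\}$, and the type is $N$.

Now let $t=N+b/a$ with $0<b<a\le N-2$. Put
\begin{gather*}
f=y^a-x^{a+1},\qquad g=x^{N-2-b}y^b,\\
\rho=2\re\bigl(\bar xf+\bar x^2g+\bar yy^{N-1}\bigr).
\end{gather*}
Along $(\tau^a,\tau^{a+1})$, the three summands have orders $\infty$, $aN+b$ and $aN+N$.
Hence $\Delta(\rho)\ge t$.

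Let $\gamma=(c_1,c_2)\tau^\mu+\cdots$ be any curve, where $\mu=\nu(\gamma)$.
We show that $v_\gamma(\rho)\le t$.
The polynomials $f$, $g$ and $y^{N-1}$ have order at least two at the origin. Therefore
\[
A_\mu=\bar c_1f+\bar c_2y^{N-1}.
\]

Suppose that $c_2\ne0$.
Then $\nu(f)=a\mu<(N-1)\mu=\nu(y^{N-1})$.
So $\nu(A_\mu)\le(N-1)\mu$, whether or not $c_1$ is zero, and $v_\gamma(\rho)\le N$ by \eqref{coefficient}.

Suppose that $c_2=0$.
After a change of parameter, $x=\tau^\mu$ and $A_\mu=f$.
If $a\nu(y)\ne(a+1)\mu$, then $\nu(f)\le(a+1)\mu$, and $v_\gamma(\rho)\le a+2\le N$.
If $a\nu(y)=(a+1)\mu$, then
\[
\nu(f)\ge(a+1)\mu>2\mu,\qquad\nu(y^{N-1})>\nu(g)=(t-2)\mu>2\mu.
\]
So the conjugate terms $x\bar f$, $x^2\bar g$ and $y\bar y^{N-1}$ do not contribute to $A_{2\mu}$.
It follows that $A_{2\mu}=g+\lambda y^{N-1}$ for a constant $\lambda$.
Thus $\nu(A_{2\mu})=(t-2)\mu$, and $v_\gamma(\rho)\le t$ by \eqref{coefficient}.
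\end{proof}

\subsection{Types with large denominators}
We finish by showing that, for each fixed $n$, the bound $N^{n-2}$ in Theorem \ref{rationality} cannot be replaced by $cN^{n-2}$ with $c<1$.
This holds for the denominator of the type, and hence also for the multiplicity of an extremal curve.
\begin{Theorem}\label{sharp}
Let $n\ge3$, and let $N\ge2n+2$ be an integer.
Then some real algebraic hypersurface in $\C^n$ has type
\[
N+\frac1{(N-n-1)^{n-2}}
\]
at the origin.
\end{Theorem}
\begin{proof}
Put $k=n-2$, $K=N-n-1$ and $a=K^k$.
Then $K>k+2$ and $N=K+k+3$.
We use the coordinates $x,y_1,\dots,y_k$ on $\C^{n-1}$, and we write $y_{k+1}=x^2$. Let
\[
f_i=y_i^K-x^{K-1}y_{i+1}\quad(1\le i\le k),\qquad f_{k+1}=x^Ky_1,
\]
and
\[
\rho=2\re\Bigl(\sum_{i=1}^k\bar y_i\,y_i^{k+1-i}f_i+\sum_{i=1}^{k+1}\bar x^{i+1}f_i\Bigr).
\]
This is a real mixed polynomial.
By Lemma \ref{normal variable} (2), it suffices to prove that $\Delta(\rho)=N+1/a$.

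Along the curve $x=\tau^a$, $y_i=\tau^{a+K^{i-1}}$, the polynomials $f_1,\dots,f_k$ vanish, and $\bar x^{k+2}f_{k+1}$ has order $aN+1$.
Hence $\Delta(\rho)\ge N+1/a$.

Let $\gamma=(c_0,c_1,\dots,c_k)\tau^\mu+\cdots$ be any curve, where $\mu=\nu(\gamma)$.
Every $f_i$ has order at least $K\mu>(k+2)\mu$ along $\gamma$.
So the terms of $\rho$ with a factor $\overline{f_i}$ do not contribute to $A_j$ for $j\le(k+2)\mu$.

Suppose that $c_i\ne0$ for some $i\ge1$, and take the largest such $i$. Then
\[
A_\mu=\sum_{l=1}^i\bar c_l\,y_l^{k+1-l}f_l.
\]
Since $\nu(y_i)=\mu<\nu(y_{i+1})$, we have $\nu(f_i)=K\mu$.
Thus the summand with $l=i$ has order $(K+k+1-i)\mu$, and the other summands have larger order.
By \eqref{coefficient}, $v_\gamma(\rho)\le K+k+1<N$.

Otherwise we may assume that $x=\tau^\mu$.
Put $\sigma=\min\{\nu(f_i)\mid 1\le i\le k+1\}$.
We claim that
\begin{equation}\label{sigma}
\sigma\le(K+1+1/a)\mu.
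\end{equation}
To prove this, we may suppose that $\nu(f_i)>(K+1)\mu$ for $1\le i\le k$.
Put $u_i=y_i/x$.
Then $f_i=x^K(u_i^K-u_{i+1})$, and so $\nu(u_i^K-u_{i+1})>\mu$ for $1\le i\le k$.
As $\nu(u_{k+1})=\nu(x)=\mu$, descending induction gives $\nu(u_i)=\mu/K^{k+1-i}$.
Hence $f_{k+1}=x^{K+1}u_1$ has order $(K+1+1/a)\mu$, which proves \eqref{sigma}.

Choose $i$ with $\nu(f_i)=\sigma$.
There are constants $\lambda_l$ such that
\[
A_{(i+1)\mu}=f_i+\sum_{l=1}^k\lambda_l\,y_l^{k+1-l}f_l.
\]
Each term of the last sum has order greater than $\sigma$, so $\nu(A_{(i+1)\mu})=\sigma$.
By \eqref{coefficient} and \eqref{sigma},
\[
v_\gamma(\rho)\le(k+2)+(K+1+1/a)=N+1/a.\qedhere
\]
\end{proof}

\end{document}
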